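\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{corollary}{\bf Corollary}

\title[Hulls that are not limits of analytic curves]{Polynomial hulls that are not limits of analytic curves, and singular sets of minimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}  We construct a compact subset of the unit sphere in $\C^2$ whose polynomial hull is nontrivial but, even locally, contains no limit of analytic curves and carries no closed positive current.  Hence polynomial hulls cannot be characterized by compact curves, of whatever topology, with their whole boundary near the set.  We use the construction to show that the singular set of a holomorphic function of $n$ variables can have topological dimension $n-1$, which is the least possible.
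\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent
The polynomial hull $\hat K$ of a compact subset $K$ of $\C^n$ consists of the points $x$ such that $|P(x)|\leq\max_K|P|$ for all polynomials $P$.  It is the zero set of the Siciak-Zahariuta extremal function $V_K$.  By the maximum principle, $\hat K$ contains every compact analytic curve with boundary in $K$.  More generally, it contains every limit of compact analytic curves whose boundaries tend to $K$.  Ever since Wermer's work on hulls of real curves \cite{Wermer1}, a guiding question has been whether the maximum principle accounts for the whole hull.  Stolzenberg \cite{Stolzenberg} showed that the first mechanism does not, by finding a nontrivial hull without analytic discs.  His example and Wermer's later one \cite{Wermer2} are, however, produced by the second mechanism.  They are limits of algebraic curves, and examples of Wermer's type can carry closed positive currents \cite{DuvalSibony, Dujardin}.

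The known descriptions of general hulls all fall short of the second mechanism.  Poletsky's analytic discs \cite{Poletsky} have most of their boundary near $K$, but not all of it.  The positive currents of Duval and Sibony \cite{DuvalSibony} satisfy an equation $dd^cT=\mu-\delta_x$, with $\mu$ a measure on $K$, but need not be closed off $K$.  L\'arusson and Sigurdsson \cite{LarussonSigurdsson} deduced from their disc formulas for the extremal function that almost all of the boundary can be placed near $K$, and all of it if $K$ is connected.  Their discs, however, are allowed to be unbounded or to meet the hyperplane at infinity.  Drinovec Drnov\v sek and Forstneri\v c \cite{DrinovecForstneric} showed that no such concession is needed when $K$ is connected and circled.  Porten \cite{Porten} showed that their theorem on discs fails for general connected sets.  This leaves the question whether the concessions disappear when curves of any genus and with any number of boundary components are admitted, or at least whether a hull is locally a limit of curves.

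Our main result, Theorem \ref{maintheorem}, answers both questions in the negative.  It provides a compact set $K$ in the unit sphere of $\C^2$, with $\hat K\neq K$, that has the following property.  If $W$ is open and $W_0\subset W$ is compact, then every analytic curve in $W$ that lies sufficiently close to $\hat K$ misses $W_0$.  The same holds for supports of closed positive currents, so no open part of $\hat K$ carries such a current.  Moreover, $\hat K$ is pluripolar.

It follows that a compact curve with boundary close to $K$ stays close to $K$, and so detects nothing of the hull (Corollary \ref{curves}).  We also obtain a bounded pseudoconvex domain in $\C^2$ that is not Runge, although it contains every compact curve whose boundary it contains (Corollary \ref{runge}).

The obstruction is topological, and this leads to our second theorem.  By Hartogs' work, the singular set of a holomorphic function has a pseudoconvex complement.  Such sets behave in many ways like complex hypersurfaces, which have real dimension $2n-2$ in $\C^n$.  Theorem \ref{secondtheorem} states that, as $Y$ runs through the nonempty closed subsets of the unit ball of $\C^n$ with pseudoconvex complement,
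$$\min\dim Y=n-1,$$
where $\dim$ is topological dimension.  In particular, a ball in $\C^2$ with a one-dimensional closed set removed can be a domain of holomorphy.  The hull in Theorem \ref{maintheorem} is such a set.

As in Wermer's example, our set is an infinite sum of multivalued functions with branch points in smaller and smaller discs.  Levenberg \cite{Levenberg} showed that Wermer's set can be made complete pluripolar.  The new feature is that each square root is replaced by a function with a compact infinite set of values, whose monodromy comes from the action of $\Z_2*\Z_2*\Z_2$ on its limit set.  That action has no invariant measure.  The principle that closed currents on a lamination correspond to invariant measures is due to Ruelle and Sullivan (see \cite{Sullivan}).  Nonamenability appears as an obstruction in the theory of Poincar\'e series in the work of McMullen \cite{McMullen} and of Barrett and Diller \cite{BarrettDiller}.  Killing cohomology at all scales is the idea behind Pontryagin's surfaces.

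There are two difficulties.  The set must be polynomially convex although no curve approximates it, and the obstruction must survive the crossings of sheets that occur in $\C^2$.  We overcome both by using Poincar\'e series with doubly exponential decay.

\medskip

We use the following notation and terminology.  The open disc in $\C$ with centre $0$ and radius $r$ is denoted $D_r$.  We write $\D=D_1$, $\T=\partial\D$ and $D=D_2$.  The open unit ball is $\B$.  Points of $\C^2$ are written $(z,w)$, and the fibre of $E\subset\C^2$ over $z$ is $E(z)=\{w:(z,w)\in E\}$.  The letter $C$ stands for constants that may change from line to line.

An analytic curve in an open set is a closed subvariety of pure dimension one.  A bordered curve is a continuous map $f:\Sigma\to\C^2$, holomorphic in the interior, where $\Sigma$ is a compact connected Riemann surface with nonempty boundary.  Sheaf cohomology with compact supports is denoted $H_c^q$, with integer coefficients unless others are indicated.  Hausdorff dimension is denoted $\dim_H$.

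\section{Thin families and paradoxical sets}

\noindent
By a {\it family} we mean a bounded set $E\subset D\times\C$ whose fibres $E(z)$, $z\in D$, are nonempty, compact, and continuous in $z$ with respect to the Hausdorff metric.  The function $d_E(z,w)=\dist(w,E(z))$ is then continuous, and we set $E^\epsilon=\{d_E\leq\epsilon\}$.  Sums, differences and scalar multiples of families are formed fibrewise.  We also set
$$E^{[k]}=\{(z,w_1,\dots,w_k): z\in\overline\D,\ w_1,\dots,w_k\in E(z)\}.$$

We call a family $E$ {\it thin of order} $\alpha\geq 0$ if it satisfies three conditions.  The first is:
\begin{enumerate}
\item[(T1)]  Outside finitely many fibres, every point of $E$ lies on the graph of a holomorphic germ that is contained in $E$.
\end{enumerate}
For the other two, we require a constant $C$ and an integer $r\geq 1$ with the following property.  For every $t\geq 1$, there are a possibly disconnected Riemann surface $S$, a proper holomorphic map $q:S\to D$ of degree at most $Ct^\alpha$, and holomorphic maps $v:S\to\C$, $\psi:S\to\C^r$, both bounded by $C$, such that:
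\begin{enumerate}
\item[(T2)]  For every $(z,w)\in E$, there is $y\in q^{-1}(z)$ with 
$$|v(y)-w|+\|\psi(y)\|\leq Ce^{-t}.$$
\item[(T3)]  If $\|\psi(y)\|<\frac12$, then $d_E(q(y),v(y))\leq Ce^{-t}$.
\end{enumerate}
Here $\|\cdot\|$ is the maximum norm.  Thus the curve $(q,v)$ passes very close to every point of $E$.  It may have other sheets far from $E$, but these are marked by $\psi$.

Scalar multiples of a thin family are thin of the same order.  If $E_1$, $E_2$ are thin of orders $\alpha_1$, $\alpha_2$, then $E_1+E_2$ is thin of order $\alpha_1+\alpha_2$.  To see this, take $v=v_1+v_2$ and $\psi=(\psi_1,\psi_2)$ on the normalization of $S_1\times_DS_2$.

\begin{proposition}
\label{thin}
Let $E$ be thin of order $\alpha$. \newline
{\rm (a)}  There are a constant $C$ and plurisubharmonic functions $u_t$, $t\geq 1$, on $D\times\C$ such that
\begin{align*}
u_t&\leq\log(d_E+e^{-t})+Ct^\alpha\log(2+|w|) &&\text{everywhere,}\\
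u_t&\geq Ct^\alpha\log\big(\tfrac12\min\{d_E,1\}\big) &&\text{where } d_E\geq Ce^{-t}.
\end{align*}
{\rm (b)}  For each $k\geq1$, there is a constant $C_k$ such that, for $t\geq1$ and $\epsilon=e^{-t}$, the set $(E^\epsilon)^{[k]}$ can be covered by $C_kt^{k\alpha}\epsilon^{-2}$ balls of radius $\epsilon$.
\end{proposition}

\begin{proof}  (a)  Let $\sigma$ be normalized Haar measure on $\T^r$.  Counting preimages with multiplicity, set
$$u_t(z,w)=\int_{\T^r}\sum_{y\in q^{-1}(z)}\log|w-v(y)-c\cdot\psi(y)|\,d\sigma(c).$$
The integrand is the logarithm of the modulus of a monic polynomial in $w$ with coefficients holomorphic in $z$, so $u_t$ is plurisubharmonic.  Every term of the sum is at most $\log(|w|+C)$.  By (T2), one of them is at most $\log(d_E+Ce^{-t})$.  This gives the upper bound.

By subharmonicity in each coordinate, the integral of the term belonging to $y$ is at least $\log\max\{|w-v(y)|,\|\psi(y)\|\}$.  By (T3), either $\|\psi(y)\|\geq\frac12$ or $|w-v(y)|\geq d_E(z,w)-Ce^{-t}$.  This gives the lower bound.

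(b)  By (T2), every point of $(E^\epsilon)^{[k]}$ is within $C\epsilon$ of a point, with the same first coordinate, of the analytic curve
$$\Gamma=\{(z,v(y_1),\dots,v(y_k)): q(y_1)=\dots=q(y_k)=z\}\subset D\times\C^k.$$
This curve is bounded and has at most $Ct^{k\alpha}$ sheets over $D$.  Let $\chi(z)\geq 0$ be a test function on $D$ that equals $1$ on $D_{3/2}$, and let $\varphi$ be the squared Euclidean norm.  Then 
$$\int_\Gamma\chi\,dd^c\varphi=\int_\Gamma\varphi\,dd^c\chi\leq Ct^{k\alpha},$$
which bounds the area of $\Gamma$ over $D_{3/2}$.  By Lelong's inequality, a ball of radius $\epsilon$ centred on $\Gamma$ over $\overline\D$ contains area at least $\pi\epsilon^2$.  So there can be at most $Ct^{k\alpha}\epsilon^{-2}$ disjoint balls of this kind, and the claim follows.
\end{proof}

We turn to the obstruction.  Let $\Delta$ be an open disc and $N$ a bounded, relatively closed subset of $\Delta\times\C$.  Every open and closed subset $A$ of a fibre $N(z)$ has the form $V\cap N(z)$, where $V\subset\C$ is open and $\partial V\cap N(z)=\varnothing$.  For all small discs $B$ about $z$, the set $N$ misses $B\times\partial V$, and we then call $N\cap(B\times V)$ a {\it box} around $A$.  A box is open in $N$ and proper over $B$.  Two boxes around $A$ agree over a neighbourhood of $z$.

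A {\it charge} on $N$ assigns to each such pair $(z,A)$ an element $m(z,A)$ of a fixed abelian group.  It is required to be finitely additive in $A$, and $m(z',V\cap N(z'))$ must be constant for $z'$ near $z$ whenever $V$ is as above.  The {\it total} $m(z,N(z))$ is then independent of $z$.  We call $N$ {\it paradoxical} if every charge on $N$ has total $0$.  A charge on a closed subset of $N$ gives a charge on $N$ by intersection, so closed subsets of paradoxical sets are paradoxical.

Let $T$ be a closed positive $(1,1)$-current on $\Delta\times\C$ with bounded support.  Its direct image in $\Delta$ is a closed current of degree zero, that is, a constant, which we call $\deg T$.  If $\deg T=0$, then $T\wedge dd^c|z|^2=0$, so
$$\int\chi\,T\wedge dd^c|w|^2=\int|w|^2\,T\wedge dd^c\chi=0$$
for all test functions $\chi(z)$, and $T=0$.  In particular, if $T$ vanishes over a smaller disc, then $T=0$.

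\begin{proposition}
\label{paradoxical}
Let $N\subset\Delta\times\C$ be paradoxical. \newline
{\rm (a)}  A closed positive $(1,1)$-current on $\Delta\times\C$ with support in $N$ is zero. \newline
{\rm (b)}  The projection induces the zero map $H_c^2(\Delta)\to H_c^2(N)$.
\end{proposition}

\begin{proof}  (a)  Let $m(z,A)$ be the degree of the part of the current in a box around $A$.  This is a real charge, and its total is the degree of the current.

(b)  Pull back the orientation class in $H_c^2(B)$ to a box $N\cap(B\times V)$ around $A$, and extend it by zero to a class $m(z,A)\in H_c^2(N)$.  This class is unchanged if $B$ is replaced by any smaller disc, so $m$ is a charge.  Its total is the image of the orientation class of $\Delta$.
\end{proof}

\section{A hull that is nowhere a limit of analytic curves}

\noindent
In this section we construct the hull.

\begin{theorem}
\label{maintheorem}
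There is a compact subset $K$ of the unit sphere in $\C^2$ with $\hat K\neq K$ such that the following hold.
\begin{enumerate}
\item[(i)]  For every open set $W\subset\C^2$ and every compact set $W_0\subset W$, there is a neighbourhood $U$ of $\hat K$ such that every closed positive $(1,1)$-current on $W$ with support in $U$ vanishes near $W_0$.  In particular, no analytic curve in $W$ that lies in $U$ meets $W_0$.
\item[(ii)]  $\hat K=\overline\B\cap\{u=-\infty\}$ for a plurisubharmonic function $u$ on a neighbourhood of $\overline\B$.
\end{enumerate}
\end{theorem}

The proof rests on three lemmas about a family $M$ attached to a given disc $\Delta\subset D$.  We begin by describing its monodromy group.

Let $e_1,e_2,e_3$ be the cube roots of unity, and let $B_j$ be the closed disc with centre $e_j$ and radius $\rho<\frac1{10}$.  The involution
$$s_j(\zeta)=e_j+\frac{\rho^2}{\zeta-e_j}$$
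interchanges the interior and the exterior of $B_j$.  By Klein's combination theorem, $s_1,s_2,s_3$ generate a Kleinian group $G\cong\Z_2*\Z_2*\Z_2$, and the closure $Q$ of $\P^1\setminus(B_1\cup B_2\cup B_3)$ is a fundamental domain for the domain of discontinuity $\Omega$.  The limit set $\Lambda=\P^1\setminus\Omega$ is the disjoint union of the compact sets $\Lambda_j=\Lambda\cap B_j$, and
\begin{equation}
\label{paradox}
s_j\Lambda_j=\Lambda\setminus\Lambda_j,\qquad j=1,2,3.
\end{equation}

For a reduced word $g=s_{j_1}\cdots s_{j_l}$ of length $|g|=l\geq1$, let $B_g=s_{j_1}\cdots s_{j_{l-1}}B_{j_l}$.  Since $|s_j'|\leq\rho$ on $B_i$ for $i\neq j$, the diameter of $B_g$ is at most $2\rho^l$.  If the reduced word $h$ begins with $g$, then $hQ\subset B_g$.  Define $\kappa$ on $\Lambda$ by $\kappa=j$ on $\Lambda_j$.  If $|g|<|h|$, then $gB_h=B_{gh}$, so $\kappa\circ g$ is constant on $\Lambda\cap B_h$.

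The quotient $\Omega/G$ is obtained by folding each boundary circle of $Q$ onto an arc, so it is a sphere.  Normalize the quotient map $\pi_0:\Omega\to\P^1$ by $\pi_0(\zeta)=\zeta+O(1/\zeta)$ at $\infty$.  It is injective on $\{|\zeta|>2\}$.  By the classical estimates for univalent functions, the image of this set contains $\{|z|>4\}$, and $\pi_0(\zeta)-\zeta$ is bounded on $\{|\zeta|\geq4\}$ independently of $\rho$.  Let $\pi$ be $\pi_0$ followed by an affine map that takes $D_5$ onto $\Delta$.

Then $Q\cap\pi^{-1}(D_3)$ is bounded independently of $\rho$.  Also, $Q\cap\pi^{-1}(\Delta)$ is the complement in $Q$ of a closed Jordan domain in $\{|\zeta|>2\}\cup\{\infty\}$.  It is connected and contains $0$ and the three circles.  Hence the union $\pi^{-1}(\Delta)$ of its translates is connected.

\begin{lemma}
\label{theta}
Let $\nu\geq16$ be an integer.  If $\rho$ is small enough, then there is a bounded holomorphic function $\theta$ on $\pi^{-1}(D)$ with $\theta(0)=1$ and
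\begin{equation}
\label{decay}
\sum_{|g|>k}|\theta(g\omega)|\leq\exp(-\nu^{k+1}),\qquad k\geq0,\quad \omega\in Q\cap\pi^{-1}(D).
\end{equation}
There is also a holomorphic function $\tau$ on $\pi^{-1}(D)$ with $|\tau|\leq C|\theta|$ and $\sum_{g\in G}\tau\circ g=1$.
\end{lemma}

\begin{proof}  For $g\neq1$ with first letter $s_j$, let $\ell_g$ be the quadratic polynomial that equals $1$ at $e_j$ and $0$ at the other two cube roots of unity.  On $\pi^{-1}(D_3)$, set
$$\beta_g(\zeta)=\frac{\ell_g(g\zeta)}{\ell_g(g0)},\qquad \theta(\zeta)=(1-\zeta^3)\prod_{g\neq1}\beta_g(\zeta)^{\nu^{|g|}}.$$
The denominators are $1+O(\rho)$.  In the estimates that follow, the constants do not depend on $\rho$, which we take small and less than $1/(6\nu)$.

Write $\zeta=h\omega$ with $\omega\in Q\cap\pi^{-1}(D_3)$ and $|h|=k$.  Let $|g|=l$, and let $i$ be the number of letters of $g$ that cancel in the product $gh$.  There are three cases.

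If $i<l$, then $g$ and $gh$ begin with the same word $g'$ of length $l-i$.  Both $g\zeta$ and $g0$ lie in $B_{g'}$, so $|\beta_g(\zeta)-1|\leq C\rho^{l-i}$.  For given $i$ and $l$ there are at most $3^{l-i}$ such $g$.  The sum over all $g$ in this case therefore satisfies
$$\sum\nu^{|g|}|\beta_g(\zeta)-1|\leq C\sum_{i=0}^k\nu^i\sum_{l>i}(3\nu\rho)^{l-i}\leq C\nu^k.$$

If $i=l<k$, then $g^{-1}$ is the initial segment of $h$ of length $l$.  The first letters of $g$ and $gh$ are consecutive letters of $h$, so they differ.  Hence $g\zeta$ is within $\rho$ of a zero of $\ell_g$, and $|\beta_g(\zeta)|\leq C\rho<1$.

If $i=l=k$, then $g=h^{-1}$ and $g\zeta=\omega$, so $|\beta_g(\zeta)|\leq C$.

It follows that the product converges locally uniformly.  For $k=0$ only the first case occurs, so $\theta$ is bounded and zero-free on $Q\cap\pi^{-1}(D_3)$.  For $k\geq1$ we have $|1-\zeta^3|\leq C\rho$.  Using this factor when $k=1$, and the second case with $l=k-1$ when $k\geq2$, we get
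$$\log|\theta(h\omega)|\leq\nu^{k-1}\log(C\rho)+C\nu^k,\qquad k\geq 1.$$
Fix $\rho$ so small that the right-hand side is at most $-2\nu^k$.  There are at most $3^k$ words of length $k$, so (\ref{decay}) follows.

For $i\geq1$, the $G$-invariant function $\sum_g(\theta\circ g)^i$ equals $p_i\circ\pi$ for a holomorphic function $p_i$ on $D_3$.  The functions $p_i$ have no common zero.  Indeed, if they all vanished at $\pi(\omega)$, $\omega\in Q$, then the entire function $x\mapsto\prod_g(1-x\theta(g\omega))$ would have logarithm $0$ near $x=0$, although it vanishes at $1/\theta(\omega)$.  So finitely many $p_i$ have no common zero in $D_{5/2}$, and there is a finite sum $\sum b_ip_i=1$ with $b_i$ holomorphic on $D_{5/2}$.  Take $\tau=\sum(b_i\circ\pi)\theta^i$.
\end{proof}

For $\zeta\in\pi^{-1}(D)$ and $\xi\in\Lambda$, set
$$F(\zeta,\xi)=\sum_{g\in G}\kappa(g\xi)\,\theta(g\zeta).$$
This function is bounded, continuous, and holomorphic in $\zeta$.  It satisfies $F(g\zeta,g\xi)=F(\zeta,\xi)$, and by (\ref{decay}) with $k=0$,
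\begin{equation}
\label{separation}
|F(0,\xi)-\kappa(\xi)|<\tfrac14.
\end{equation}
Since $\pi$ is open, the formula
$$M(\pi(\zeta))=F(\zeta,\Lambda)$$
defines a family $M$.

\begin{lemma}
\label{Mthin}
The family $M$ is thin of order $\alpha=\log16/\log\nu$.
\end{lemma}

\begin{proof}  Condition (T1) holds off the six critical values of $\pi$.  Given $t\geq1$, choose $k$ with $\nu^k\leq t<\nu^{k+1}$.  Let $\Xi\subset\Lambda$ contain one point from each of the $3\cdot2^k$ discs $B_h$ with $|h|=k+1$.  Let $H$ be the set of words of length at most $3k$, so $\#H\leq3\cdot8^k$.  Define an action $*$ of $G$ on $H$ by letting $s_j*b=s_jb$ if $s_jb\in H$, and $s_j*b=b$ otherwise.

On $\pi^{-1}(D)\times H\times\Xi$, set
$$v(\zeta,b,\xi)=\sum_{g\in G}\kappa((g*b)\xi)\,\theta(g\zeta),\qquad \psi(\zeta,b,\xi)=\sum_{g:\,|g*b|>k}\tau(g\zeta).$$
These functions are bounded independently of $t$.  They are invariant under the action $g(\zeta,b,\xi)=(g\zeta,g*b,\xi)$, so they descend to the quotient Riemann surface $S$.  The map $q:S\to D$ induced by $\pi$ is proper of degree $\#H\cdot\#\Xi\leq9\cdot16^k\leq9t^\alpha$.

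Represent a point of $S$ by $(\omega,b,\xi)$ with $\omega\in Q$.  By (\ref{decay}), the terms with $|g|>k$ contribute $O(e^{-t})$ to $v$, to $\psi$ and to $F(\omega,\cdot)$.  If $|b|\leq2k$, then $g*b=gb$ for $|g|\leq k$, so $v=F(\omega,b\xi)+O(e^{-t})$.  If $|b|>2k$, then $|g*b|>k$ for $|g|\leq k$, so $\psi=1+O(e^{-t})$.  This proves (T3) for large $t$, and hence for all $t\geq1$ with a larger constant.

Finally, if $\xi'\in\Lambda$, take $\xi\in\Xi$ in the same disc $B_h$.  At $(\omega,1,\xi)$ we have $v=F(\omega,\xi')+O(e^{-t})$ and $\psi=O(e^{-t})$.  This is (T2).
\end{proof}

By choosing $\nu$ large, we can make $\alpha$ as small as we like.  The key lemma says that the effect of (\ref{paradox}) persists when another thin family is added to $M$.

\begin{lemma}
\label{mainlemma}
Let $E$ be thin of order $\beta$, with $\alpha+\beta<\frac12$.  For almost every $a\in\C$, there is $\epsilon>0$ such that $(E+aM)^\epsilon\cap(\Delta\times\C)$ is paradoxical.
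\end{lemma}

We first show how the theorem follows, and then return to Lemma \ref{mainlemma}.

\begin{proof}[Proof of Theorem \ref{maintheorem}]  Enumerate the discs in $D$ with rational centres and radii as $\Delta_1,\Delta_2,\dots$.  Let $M_J$ be a family attached to $\Delta_J$ as above, thin of order at most $2^{-J-2}$.  Starting from $L_0=D\times\{0\}$ and $\delta_0=\frac14$, we define families $L_J=L_{J-1}+a_JM_J$, thin of order less than $\frac14$, and positive numbers $\epsilon_J$, $t_J$, $\delta_J$ as follows.

By Lemma \ref{mainlemma}, choose $a_J$ and $\epsilon_J$ so that $a_JM_J\subset\{|w|\leq\delta_{J-1}/2\}$ and $L_J^{\epsilon_J}$ is paradoxical over $\Delta_J$.  Apply Proposition \ref{thin} to $L_J$, and set $\eta_J=e^{-t_J}$ and $\phi_J=\max\{u_{t_J}/t_J,-1\}$.  If $t_J\geq J$ is large enough, then:
\begin{enumerate}
\item[(a)]  $\phi_J\leq2^{-J}$ where $|w|\leq J$.
\item[(b)]  $\phi_J\leq-\frac12$ on $L_J^{\eta_J}$, and $\phi_J\geq-2^{-J}$ where $d_{L_J}\geq1/J$.
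\item[(c)]  For $k\leq J$, the set $(L_J^{\eta_J})^{[k]}$ can be covered by $\eta_J^{-2-1/J}$ balls of radius $\eta_J$.
\end{enumerate}
Finally, let $\delta_J=\frac12\min\{\delta_{J-1},\epsilon_J,\eta_J\}$.

The fibres of $L_J$ converge uniformly to those of a family $L\subset\{|w|\leq\frac14\}$, and $L(z)$ is within Hausdorff distance $\delta_J$ of $L_J(z)$.  In particular, $d_{L_J}<\min\{\epsilon_J,\eta_J\}$ on $L$.  By (a) and (b), $u=\sum\phi_J$ is plurisubharmonic on $D\times\C$ and
$$L=\{u=-\infty\}.$$
Hence the fibres of $L$ are polar, and therefore totally disconnected.

For a polynomial $P$, the function $z\mapsto\max_{w\in L_J(z)}|P(z,w)|$ is continuous.  By (T1), it is subharmonic off a finite set, and so on all of $D$.  By uniform convergence, the same holds for $L$.  This gives the inclusion $\supset$ in the formula
\begin{equation}
\label{hull}
(L\cap\{|z|=r\})^\wedge=L\cap\{|z|\leq r\},\qquad 0<r<2.
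\end{equation}
The other inclusion holds because polynomial and plurisubharmonic hulls agree in the convex domain $D\times\C$ (\cite{Hormander}, Theorem 4.3.4).

Let $K=L\cap\partial\B$.  By (\ref{hull}) with $r=\frac32$ and Rossi's local maximum principle (see \cite{Stout}), $\hat K=L\cap\overline\B$.  This set contains $\{0\}\times L(0)\subset\B$, so $\hat K\neq K$, and (ii) holds.

To prove (i), it is enough by compactness to find, for each $x\in W$, a set $U$ that works for some neighbourhood of $x$.  This is clear if $x\notin\hat K$.  If $x\in\hat K$, then, the fibres of $L$ being totally disconnected, $x$ has a neighbourhood $B\times V\Subset W\cap(D\times\C)$, with $B$ a disc, such that $L$ misses $\overline B\times\partial V$.  Choose $J$ with $\Delta_J\subset B$, and set
$$U=\{d_{L_J}<\epsilon_J\}\setminus(\overline B\times\partial V).$$
Let $T$ be a closed positive $(1,1)$-current on $W$ with support in $U$.  Its restriction to $B\times V$ extends by zero to a closed positive current on $B\times\C$ with support in $L_J^{\epsilon_J}$.  By Proposition \ref{paradoxical}, this current vanishes over $\Delta_J$, and hence over $B$.  So $T=0$ on $B\times V$.
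\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlemma}]  Choose a connected open set $O\Subset\pi^{-1}(\Delta)$ that contains $0$, $s_1(0)$, $s_2(0)$ and $s_3(0)$.  For $\zeta\in O$, the fibre of $E+aM$ over $\pi(\zeta)$ is the union of the three compact sets
$$A_j(\zeta)=E(\pi(\zeta))+aF(\zeta,\Lambda_j),$$
which vary continuously with $\zeta$.  Let $Z$ be the closed subset of $O$ where they fail to be mutually disjoint.  Thus $\zeta\in Z$ if and only if
$$a\big(F(\zeta,\xi)-F(\zeta,\xi')\big)\in(E-E)(\pi(\zeta))$$
for some $\xi,\xi'$ with $\kappa(\xi)\neq\kappa(\xi')$.

We claim that $Z$ is polar for almost every $a$.  For some $k_0$, the set $O$ is covered by the translates $hQ$ with $|h|\leq k_0$.  For $\nu^k\leq t<\nu^{k+1}$, let $\Xi_t\subset\Lambda$ contain one point from each disc $B_h$ with $|h|=k+k_0+1$.  Then $\#\Xi_t\leq Ct^\alpha$.  By (\ref{decay}), each $\xi\in\Lambda$ can be replaced by a point of $\Xi_t$ without changing $\kappa(\xi)$, and with a change of $O(e^{-t})$ in $F(\cdot,\xi)$ on $O$.

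The family $E-E$ is thin of order $2\beta$.  By (T2), its fibre over $\pi(0)$ is covered by $Ct^{2\beta}$ discs of radius $Ce^{-t}$.  By (\ref{separation}), $|F(0,\xi)-F(0,\xi')|>\frac12$ if $\kappa(\xi)\neq\kappa(\xi')$.  Set $\gamma=2\alpha+2\beta<1$.  It follows that the set of $a$ for which $0\in Z$ is covered, for every $t$, by $Ct^\gamma$ discs of radius $Ce^{-t}$.  It therefore has area zero.  Fix $a$ outside it.

Let $u_t$ be the functions given by Proposition \ref{thin} for $E-E$, and set
$$h_t(\zeta)=\sum_{\substack{\xi,\xi'\in\Xi_t\\ \kappa(\xi)\neq\kappa(\xi')}}u_t\big(\pi(\zeta),\,a(F(\zeta,\xi)-F(\zeta,\xi'))\big),\qquad\zeta\in O.$$
Then $h_t$ is subharmonic and $h_t\leq Ct^\gamma$.  At a point of $Z$, one of the arguments of $u_t$ has $d_{E-E}\leq Ce^{-t}$, so $h_t\leq-t+Ct^\gamma$ on $Z$.  Since $0\notin Z$, compactness gives a positive lower bound, independent of $t$, for $d_{E-E}$ at all the arguments that occur in $h_t(0)$.  So $h_t(0)\geq-Ct^\gamma$ for large $t$.  The sum of $h_t/t$ over all sufficiently large powers $t$ of $2$ is therefore subharmonic on $O$, finite at $0$, and equal to $-\infty$ on $Z$.  This proves the claim.

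A closed polar set is nowhere dense and does not disconnect a domain.  Hence there are a point $\zeta_1$ near $0$ and a connected open set $O'\Subset O\setminus Z$ that contains $\zeta_1$ and the three points $s_j\zeta_1$.  Choose $\epsilon>0$ so that the sets $A_j(\zeta)$ are more than $3\epsilon$ apart for all $\zeta\in O'$.

Let $m$ be a charge on $N=(E+aM)^\epsilon\cap(\Delta\times\C)$.  For $\zeta\in O'$, the closed $\epsilon$-neighbourhoods $A_j^\epsilon(\zeta)$ of the sets $A_j(\zeta)$ partition $N(\pi(\zeta))$.  If $V$ is the open $\frac32\epsilon$-neighbourhood of $A_j(\zeta)$, then $\partial V$ misses $N(\pi(\zeta))$, and $V\cap N(\pi(\zeta'))=A_j^\epsilon(\zeta')$ for $\zeta'$ near $\zeta$.  So
$$m_j=m(\pi(\zeta),A_j^\epsilon(\zeta))$$
is locally constant, and hence constant, on $O'$.

By (\ref{paradox}) and the invariance of $F$, the set $A_j(s_j\zeta_1)$ is the union of the two sets $A_i(\zeta_1)$ with $i\neq j$.  Since $\pi(s_j\zeta_1)=\pi(\zeta_1)$, we get
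$$m_1=m_2+m_3,\qquad m_2=m_1+m_3,\qquad m_3=m_1+m_2.$$
Adding these equations shows that the total $m_1+m_2+m_3$ is $0$.
\end{proof}

\section{Bordered curves with boundary near a compact set}

\noindent
We keep the notation of the proof of Theorem \ref{maintheorem}.  By Poletsky's theorem, every point of $\hat K$ is the centre of analytic discs with most of their boundary near $K$.  If we ask for all of the boundary, then the entire hull is lost, whatever topology the curves are allowed to have.

\begin{corollary}
\label{curves}
Let $K$ be as in Theorem \ref{maintheorem}.  For every neighbourhood $U_1$ of $K$, there is a neighbourhood $U_0$ of $K$ such that every bordered curve $f:\Sigma\to\C^2$ with $f(\partial\Sigma)\subset U_0$ has $f(\Sigma)\subset U_1$.
\end{corollary}

\begin{proof}  We may assume that $U_1$ is open.  Let $K_1\subset U_1$ be a compact neighbourhood of $K$.  Apply Theorem \ref{maintheorem} with $W=\C^2\setminus K_1$ and $W_0=2\overline\B\setminus U_1$ to get a neighbourhood $U\subset2\B$ of $\hat K$.  Take a neighbourhood $U_0\subset K_1$ of $K$ so small that the hull of $\overline U_0$ lies in $U$.  If $f(\partial\Sigma)\subset U_0$, then $f(\Sigma)\subset U$ and $f$ is proper over $W$.  So $f(\Sigma)\cap W$ is empty or an analytic curve in $W$, and it misses $W_0$.
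\end{proof}

Connectedness does not help, as the next result shows.

\begin{corollary}
\label{runge}
There is a bounded connected pseudoconvex open set $X\subset\C^2$ with the following properties.
\begin{enumerate}
\item[(i)]  Every bordered curve with $f(\partial\Sigma)\subset X$ has $f(\Sigma)\subset X$.
\item[(ii)]  The hull of some connected compact subset of $X$ is not contained in $\overline X$.  Thus $X$ is not Runge, and $V_X$ has zeros outside $\overline X$.
\end{enumerate}
\end{corollary}

So the points at infinity in the disc formula for $V_X$ of a connected open set (see \cite{LarussonSigurdsson}) cannot be traded for handles, even where $V_X=0$.

\begin{proof}  The compact set $P=(L\cap\overline\D^2)\cup(\{1\}\times\overline\D)$ is the part of $\overline\D^2$ where $u+\log|z-1|=-\infty$, so it is polynomially convex.  The projection $L\cap\{|z|=1\}\to\T$ is open, because the fibres vary continuously.  Hence every nonempty open and closed subset of $L\cap\{|z|=1\}$ meets the fibre over $1$, and $P_1=P\cap\{|z|=1\}$ is connected.

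Take $J$ with $\Delta_J=D_{1/2}$, and a bounded open polynomial polyhedron $U$ with
$$P\subset U\subset\{d_{L_J}<\epsilon_J\}\cup\{|z|>\tfrac12\}.$$
Let $X$ be the component of $U\cap\{|z|>\frac12\}$ that contains $P_1$.  It is pseudoconvex.  By (\ref{hull}), $\hat P_1$ meets the line $z=0$, which proves (ii).

If $f(\partial\Sigma)\subset X$, then $f(\Sigma)\subset U$, and $f$ is proper over $D_r\times\C$ for some $r>\frac12$.  The closed positive current $f_*[\Sigma]$ on $D_r\times\C$ vanishes over $D_{1/2}$ by Proposition \ref{paradoxical}, and hence over $D_r$.  So the connected set $f(\Sigma)$ lies in $U\cap\{|z|>\frac12\}$, and thus in $X$.
\end{proof}

\section{Singular sets of minimal dimension}

\noindent
All spaces in this section are locally compact, separable, metrizable and finite-dimensional.  We use the following standard facts about such a space $X$ (see \cite{Bredon}, Section II.16, and \cite{Engelking}).
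\begin{enumerate}
\item[(D1)]  $H_c^q(X,\mathcal F)=0$ for every sheaf $\mathcal F$ if $q>\dim X$.  Hence the functor $H_c^{\dim X}(X,\cdot)$ is right exact.
\item[(D2)]  (Alexandroff.)  If $X\neq\varnothing$, then $\dim X$ is the largest $q$ such that $H_c^q(V)\neq0$ for some open subset $V$ of $X$.
\item[(D3)]  (Hurewicz.)  If $X\to X'$ is continuous and no fibre contains a nontrivial continuum, then $\dim X\leq\dim X'$.
\end{enumerate}
The last statement is usually given for compact $X$, and extends by the countable sum theorem.  We also use the fact that dimension is subadditive under products.

\begin{proposition}
\label{dimensionone}
The family $L$ constructed in Section 3 has $\dim L\leq1$.
\end{proposition}

\begin{proof}  Let $V\subset L$ be open, and let $p:V\to D$ be the projection.  Its fibres have dimension at most $0$, so $H_c^q(V)=H_c^q(D,p_!\Z)$.  This group vanishes for $q>2$.

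The stalk of $p_!\Z$ at $z$ is generated by the characteristic functions of the compact open subsets of $V(z)$.  Each of these subsets has a box $A\subset V$ around it, lying over some disc $B$.  So $p_!\Z$ is a quotient of a direct sum of sheaves $\Z_B$, one for each box in $V$.  By right exactness, $H_c^2(V)$ is generated by the images of the maps
$$H_c^2(B)\to H_c^2(A)\to H_c^2(V).$$
Choose $\Delta_J\subset B$.  The map $H_c^2(\Delta_J)\to H_c^2(B)$ is an isomorphism, and the part of $A$ over $\Delta_J$ is a closed subset of a paradoxical set.  By Proposition \ref{paradoxical}, the map $H_c^2(B)\to H_c^2(A)$ is therefore zero.  Thus $H_c^2(V)=0$, and (D2) applies.
\end{proof}

In $\C^n$, the product $L\times\C^{n-2}$ only brings the dimension down to $2n-3$.  We do better with a generic image of $L^{n-1}$.

\begin{theorem}
\label{secondtheorem}
Let $n\geq2$ and let $\B$ be the unit ball in $\C^n$.  There is a closed subset $Y$ of $\B$ with $\dim Y=n-1$ such that $\B\setminus Y$ is a domain of holomorphy.  No nonempty closed subset of $\B$ of smaller dimension has a pseudoconvex complement.
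\end{theorem}

The lower bound is a standard consequence of the theorem of Andreotti and Frankel \cite{AndreottiFrankel} that a Stein manifold of dimension $n$ has no homology above degree $n$.  In the construction, the general position argument is of the kind used in \cite{SauerYorkeCasdagli}, and the estimate for the dimension of an image in terms of multiple points goes back to Zarelua \cite{Zarelua}.

\begin{proof}  Suppose that $Y\neq\varnothing$ is closed in $\B$, that $\B\setminus Y$ is pseudoconvex, and that $d=\dim Y<2n$.  By (D2), $H_c^d(V)\neq0$ for some open $V\subset Y$.  Write $V$ as a union of sets $Y\cap B$, with $B\subset\B$ a ball.  By right exactness, $H_c^d(Y\cap B)\neq0$ for one of them.  By Alexander duality, this group is $\tilde H_{2n-d-1}(B\setminus Y)$.  Since $B\setminus Y$ is Stein, $2n-d-1\leq n$, that is, $d\geq n-1$.

For the construction, let $m=n-1$ and $L'=L\cap(\D\times\C)$.  View $X=(L')^m$ as a subset of $\D^m\times\C^m$, with points $(z,w)$.  Let $\mathcal P$ be the space of polynomials on $\C^{2m}$ of degree at most $2m(m+1)$.  For $\Phi\in\mathcal P$, the map
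$$f:X\to\D^m\times\C,\qquad f(z,w)=(z,\Phi(z,w)),$$
is proper, so $Y=f(X)$ is closed.

On the complement of $Y$, consider the function
$$(z,s)\mapsto\max\big\{|s-\Phi(z,w)|^{-1}: w\in L(z_1)\times\dots\times L(z_m)\big\}.$$
It is continuous and tends to $\infty$ at $Y$.  It is the locally uniform limit of the analogous functions formed with $L_J$.  These are continuous, and by (T1) they are plurisubharmonic off finitely many hyperplanes, and hence wherever they are defined.  So the complement of $Y$ in $\D^m\times\C$ is pseudoconvex.  It suffices to show that $\dim Y\leq m$ for some $\Phi$.  We can then restrict to a ball centred on $Y$ and rescale.  The complement is connected because $m\leq 2n-2$, and the lower bound gives $\dim Y=m$.

Let $X_k$ be the space of ordered $k$-tuples of distinct points of $X$ with the same image under $f$.  We claim that, for almost every $\Phi$,
\begin{equation}
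\label{multiple}
X_{m+2}=\varnothing\qquad\text{and}\qquad\dim X_k\leq m-k+1\quad\text{for } 1\leq k\leq m+1.
\end{equation}
For $k=1$, this follows from Proposition \ref{dimensionone}.  For the other cases we need two observations.

First, by property (c) in the proof of Theorem \ref{maintheorem}, a product of $l$ sets of the form $L^{[k]}$ can be covered, for all large $J$, by $\eta_J^{-l(2+1/J)}$ sets of diameter $C\eta_J$.  So it has Hausdorff dimension at most $2l$.

Second, let $\mathcal S$ be a set of $i$-tuples of distinct points in $\C^{2m}$, where $i\leq2m(m+1)$.  Impose $c$ fixed independent complex linear equations on the values of $\Phi$ at these $i$ points, and let $\mathcal S_\Phi\subset\mathcal S$ be the set of solutions.  Then, for almost every $\Phi$,
\begin{equation}
\label{generic}
\dim_H\mathcal S_\Phi\leq\dim_H\mathcal S-2c,
\end{equation}
where a negative bound means that $\mathcal S_\Phi$ is empty.  Indeed, polynomials in $\mathcal P$ interpolate arbitrary values at $i$ points.  So the pairs $(x,\Phi)$ that satisfy the equations form a smooth vector bundle of real rank $\dim_\R\mathcal P-2c$ over the manifold of all $i$-tuples $x$ of distinct points.  Its restriction to $\mathcal S$ has Hausdorff dimension at most $\dim_H\mathcal S+\dim_\R\mathcal P-2c$.  If this is less than $\dim_\R\mathcal P$, then its projection to $\mathcal P$ is a null set.  Otherwise, (\ref{generic}) follows from Eilenberg's inequality for that projection (\cite{Federer}, 2.10.25).

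Let $\mathcal T_k$ be the set of $k$-tuples of distinct points of $X$ with the same $z$.  Up to repetition of coordinates, it is a subset of $(L^{[k]})^m$, and $X_k$ is cut out of it by $k-1$ equations.  For $k=m+2$, the bound in (\ref{generic}) is at most $2m-2(m+1)<0$, so $X_{m+2}=\varnothing$.

Now let $2\leq k\leq m+1$.  Write $z=(z',z'')$, where $z'$ consists of the first $k-1$ coordinates.  Let $\mathcal S$ be the set of $2m$-tuples of elements of $\mathcal T_k$ that have the same $z''$ and mutually distinct $z'$.  Such a tuple consists of $2mk$ distinct points, and $\mathcal S$ is a subset of
$$(L^{[k]})^{2m(k-1)}\times(L^{[2mk]})^{m-k+1}.$$
The condition that all $2m$ elements lie in $X_k$ amounts to $2m(k-1)$ independent equations.  So, for almost every $\Phi$,
$$\dim_H\mathcal S_\Phi\leq2(m-k+1)<2m.$$

Map $X_k$ to $(L')^{m-k+1}$ by taking the last $m-k+1$ factors of the first point.  Suppose that a fibre contains a nontrivial continuum.  On it, $z''$ is constant, but $z'$ is not, because the fibres of $L$ are totally disconnected.  So some real coordinate of $z'$ takes all values in an interval.  Choosing $2m$ points of the continuum with distinct values of this coordinate, we see that a linear image of $\mathcal S_\Phi$ contains an open subset of $\R^{2m}$.  This is impossible.  Now (D3) and Proposition \ref{dimensionone} complete the proof of (\ref{multiple}).

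Fix $\Phi$ satisfying (\ref{multiple}).  Let $\A_k$ be the sheaf on $Y$ whose sections over an open set $V$ are the alternating, locally constant, integer-valued functions on the $k$-fold fibre product of $f^{-1}(V)$ over $V$.  Since $f$ is proper with finite fibres, the stalk of $\A_k$ at $y$ is the group of $(k-1)$-cochains of the simplex with vertex set $f^{-1}(y)$.  The coboundary maps therefore give an exact sequence
$$0\to\Z_Y\to\A_1\to\A_2\to\dots\to\A_{m+1}\to0.$$
A section of $\A_k$ vanishes near every tuple with a repeated entry.  Hence $\A_k$ is the direct image with proper supports of the sign local system on the quotient of $X_k$ by the free action of the symmetric group.  This quotient has the same dimension as $X_k$ and has finite fibres over $Y$.  By (D1) and (\ref{multiple}), $H_c^q(V,\A_k)=0$ for $q>m-k+1$.  The exact sequence now gives $H_c^q(V)=0$ for all $q>m$ and all open $V\subset Y$.  By (D2), $\dim Y\leq m$.
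\end{proof}

For $n=2$ we may take $\Phi(z,w)=w$ in this proof.  Thus the hull in Theorem \ref{maintheorem} has topological dimension exactly one, and its complement in the ball is a domain of holomorphy.

\begin{thebibliography}{99}

\bibitem{AndreottiFrankel}
A. Andreotti and T. Frankel, {\it The Lefschetz theorem on hyperplane sections}, Ann. of Math. (2) {\bf 69} (1959), 713--717.

\bibitem{BarrettDiller}
D. E. Barrett and J. Diller, {\it Contraction properties of the Poincar\'e series operator}, Michigan Math. J. {\bf 43} (1996), 519--538.

\bibitem{Bredon}
G. E. Bredon, {\it Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{DrinovecForstneric}
B. Drinovec Drnov\v sek and F. Forstneri\v c, {\it Characterizations of projective hulls by analytic discs}, Illinois J. Math. {\bf 56} (2012), 53--65.

\bibitem{Dujardin}
R. Dujardin, {\it Wermer examples and currents}, Geom. Funct. Anal. {\bf 20} (2010), 398--415.

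\bibitem{DuvalSibony}
J. Duval and N. Sibony, {\it Polynomial convexity, rational convexity, and currents}, Duke Math. J. {\bf 79} (1995), 487--513.

\bibitem{Engelking}
R. Engelking, {\it Dimension theory}, North-Holland, 1978.

\bibitem{Federer}
H. Federer, {\it Geometric measure theory}, Springer, 1969.

\bibitem{Hormander}
L. H\"ormander, {\it An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{LarussonSigurdsson}
F. L\'arusson and R. Sigurdsson, {\it Siciak-Zahariuta extremal functions, analytic discs and polynomial hulls}, Math. Ann. {\bf 345} (2009), 159--174.

\bibitem{Levenberg}
N. Levenberg, {\it On an example of Wermer}, Ark. Mat. {\bf 26} (1988), 155--163.

\bibitem{McMullen}
C. McMullen, {\it Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. {\bf 97} (1989), 95--127.

\bibitem{Poletsky}
E. A. Poletsky, {\it Holomorphic currents}, Indiana Univ. Math. J. {\bf 42} (1993), 85--144.

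\bibitem{Porten}
E. Porten, {\it Polynomial hulls and analytic discs}, Proc. Amer. Math. Soc. {\bf 145} (2017), 4443--4448.

\bibitem{SauerYorkeCasdagli}
T. Sauer, J. A. Yorke and M. Casdagli, {\it Embedology}, J. Statist. Phys. {\bf 65} (1991), 579--616.

\bibitem{Stolzenberg}
G. Stolzenberg, {\it A hull with no analytic structure}, J. Math. Mech. {\bf 12} (1963), 103--111.

\bibitem{Stout}
E. L. Stout, {\it Polynomial convexity}, Birkh\"auser, 2007.

\bibitem{Sullivan}
D. Sullivan, {\it Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. {\bf 36} (1976), 225--255.

\bibitem{Wermer1}
J. Wermer, {\it The hull of a curve in $\C^n$}, Ann. of Math. (2) {\bf 68} (1958), 550--561.

\bibitem{Wermer2}
J. Wermer, {\it Polynomially convex hulls and analyticity}, Ark. Mat. {\bf 20} (1982), 129--135.

\bibitem{Zarelua}
A. V. Zarelua, {\it Finite-to-one mappings of topological spaces and cohomology manifolds} (Russian), Sibirsk. Mat. Zh. {\bf 10} (1969), 64--92.

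\end{thebibliography}

\end{document}
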